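\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\HKR}{\mathrm{HKR}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

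\title[Complex Poisson manifolds without quantization]{On the Curvature Anomaly in Complex Geometry: Poisson and Symplectic Manifolds without Deformation Quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth target, the curvature anomaly of the globalized Poisson Sigma Model can always be cancelled, and Kontsevich's star product exists globally. We show that the corresponding existence theorem is false for complex targets. We construct a compact complex Poisson manifold that has no deformation quantization by a sheaf of algebras, even modulo $\hbar^3$ and even if its complex structure is allowed to deform. We also show that no neighborhood of the units in its local symplectic groupoid can be quantized. In particular, there are holomorphic symplectic manifolds without any deformation quantization.
\end{abstract}

\maketitle
\tableofcontents

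\section{Introduction}

\subsection{Motivation}
Kontsevich's formula \cite{K1}, which is the perturbative expansion of the Poisson Sigma Model on the disk \cite{CF}, defines a star product in a coordinate chart. To obtain a global product one applies it in each tangent space and deforms the Grothendieck connection \cite{CFT}. The deformed connection $\calD_\mathsf{G}$ has a curvature $F$. Cattaneo, Moshayedi and Wernli \cite{CMW} identified $F$ as an anomaly of the boundary condition $\boldsymbol\eta=0$ and removed it with a counterterm $\gamma$ solving
\[
F+\calD_\mathsf{G}\gamma+\gamma\star\gamma=0 .
\]
Their purpose is to quantize the symplectic groupoid of the target; see \cite{CL} for recent work on this program. The counterterm exists because the sheaf of smooth functions has no higher cohomology. On a complex manifold $X$ the obstructions lie in $H^2(X,\calO)$, and one is led to a basic question:
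\begin{quote}
\emph{Does every complex Poisson manifold, or at least every holomorphic symplectic manifold, have a deformation quantization?}
\end{quote}

There are two kinds of partial answers. First, a quantization always exists in a weaker sense, as a stack of algebroids. This goes back to Kashiwara \cite{Kas}, Kontsevich \cite{K2} and Polesello--Schapira \cite{PS}; see \cite{CH,Y2,KS} for the general theory. Second, a sheaf of algebras exists under cohomological hypotheses. Yekutieli \cite{Y1} assumes the vanishing of higher cohomology groups. In the symplectic case, Nest--Tsygan \cite{NT} and Bezrukavnikov--Kaledin \cite{BK} assume that $H^i(X,\C)\to H^i(X,\calO)$ is onto for $i=1,2$. Kontsevich \cite[Section 1.5]{K2} observed that it is hard to describe which quantizations are sheaves of algebras.

In the symplectic case the first Rozansky--Witten class is known to enter the obstruction \cite{NT,BGNT}. Its nonvanishing does not answer the question, because one may twist the algebroid and deform the complex structure. On a K3 surface, for instance, the class is nonzero and quantizations exist. To our knowledge, no complex Poisson manifold without a quantization was known.

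\subsection{Main results}
We answer both parts of the question in the negative. A quantization always means a sheaf of algebras, as in Definition \ref{defn:quant}.

\begin{thm*}[\ref{thm:poisson}]
There is a compact complex Poisson manifold $(X,\pi)$ of dimension $7$ that has no quantization modulo $\hbar^3$.
\end{thm*}

\begin{thm*}[\ref{thm:symplectic}]
Let $M$ be the holomorphic local symplectic groupoid of this manifold. No open neighborhood of the units in $M$ has a quantization modulo $\hbar^3$. In particular, there is a holomorphic symplectic manifold of dimension $14$ without any deformation quantization.
\end{thm*}

The order is optimal, since $fg+\frac\hbar2\{f,g\}$ is always a quantization modulo $\hbar^2$. The theorems show that algebroid stacks cannot be avoided, and that the hypothesis of Nest and Tsygan cannot be dropped. The manifold $X$ is necessarily not K\"ahler (Proposition \ref{prop:kahler}). Our examples are not algebraic and $M$ is not compact; we do not settle the question for algebraic varieties.

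Let us describe the idea informally. The symplectic leaves of $X$ of maximal dimension are K3 surfaces. Their periods $x(u,v)$ are homogeneous polynomials on a curve in $\PP^2\ni(u:v:w)$, and $\pi$ is proportional to a power $w^m$. The anomaly deforms the period relation $x\cdot x=0$ into
\[
(x+\hbar x'+\hbar^2x'')\cdot(x+\hbar x'+\hbar^2x'')=c\,\hbar^2w^{2m},\qquad c\neq0 .
\]
We arrange that $x'$ and $x''$ have to be polynomials and that the values of $x$ span the cohomology of a K3 surface. The first order equation then forces $x'$ to vanish at $(0:0:1)$, where $x$ vanishes as well. The second order equation fails at that point.

\subsection{Summary}
\begin{itemize}
\item In Section \ref{sec:review} we fix notation and recall the formality theorem for complex manifolds.
\item In Section \ref{sec:anomaly} we derive the equations that any quantization imposes.
\item In Section \ref{sec:K3} we construct a family of K3 surfaces and compute its anomaly.
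\item In Section \ref{sec:poisson} we construct $X$ and show that the equations have no solution.
\item In Section \ref{sec:groupoid} we transfer the obstruction to the symplectic groupoid.
\item In Section \ref{sec:outlook} we list the remaining questions.
\end{itemize}

\section{Review of deformation quantization on complex manifolds}\label{sec:review}

\subsection{Quantizations}
Let $(X,\pi)$ be a complex manifold with a holomorphic Poisson structure.

\begin{defn}[Quantization]\label{defn:quant}
A \textsf{quantization modulo $\hbar^k$} is a sheaf of algebras over $\C[\hbar]/\hbar^k$ glued from the following data on an open cover $(U_i)$:
\begin{itemize}
\item associative products $f\star_ig=fg+\hbar B_{1,i}(f,g)+\dotsb$ on $\calO_{U_i}[\hbar]/\hbar^k$, given by holomorphic bidifferential operators, with $B_{1,i}(f,g)-B_{1,i}(g,f)=\pi(\dd f,\dd g)$;
\item algebra isomorphisms $g_{ij}=1+O(\hbar)$ on the overlaps, given by holomorphic differential operators, with $g_{ij}g_{jk}=g_{ik}$.
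\end{itemize}
A \textsf{quantization} is defined in the same way over $\C[[\hbar]]$.
\end{defn}

These are the DQ-algebras of \cite{KS}. We do not ask for a global isomorphism with $\calO_X[[\hbar]]$, so the $g_{ij}$ may deform the complex structure.

\subsection{Characteristic classes}
The Schouten bracket and the cup product give a bracket on $\bigoplus H^q(X,\Lambda^pT_X)$. We use two standard facts about a class $\kappa\in H^1(X,T_X)$.
\begin{itemize}
\item For a cohomology class $\nu$ with values in a tensor bundle, the Lie derivative $L_\kappa\nu$ vanishes if $\nu$ extends to the first order deformation defined by $\kappa$.
\item If $\kappa$ is the Kodaira--Spencer class of a family over a disk, then $[\kappa,\kappa]=0$.
\end{itemize}
Let $c_1\in H^1(X,\Omega^1)$ and $\ch_2\in H^2(X,\Omega^2)$ be the characteristic classes of $T_X$, defined through its Atiyah class. They extend to every deformation, so
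\begin{equation}\label{eq:Lch}
L_\kappa\ch_2=0\qquad\text{for all }\kappa\in H^1(X,T_X).
\end{equation}

\begin{defn}[Anomaly classes]
With $\pi^\sharp\colon\Omega^1\to T_X$ the anchor of $\pi$, we put
\[
\theta_X:=\iota_\pi\ch_2\in H^2(X,\calO),\qquad \Gamma_X:=(\Lambda^2\pi^\sharp)(\ch_2)\in H^2(X,\Lambda^2T_X).
\]
\end{defn}
For symplectic $X$, the class $\theta_X$ is a multiple of the first Rozansky--Witten class \cite{Kap}.

\subsection{Formality}
Let $\calD_{poly}$ be the Hochschild complex of holomorphic polydifferential operators. The following theorem was predicted by Kontsevich \cite{K1}.

\begin{thm}[Calaque--Van den Bergh \cite{CV}; see also \cite{LSX}]\label{thm:CV}
On any complex manifold, contraction with $\td^{1/2}$ followed by the Hochschild--Kostant--Rosenberg map is an isomorphism of Gerstenhaber algebras
\[
\HKR\circ\iota_{\td^{1/2}}\colon\bigoplus_{p,q}H^q(X,\Lambda^pT_X)\longrightarrow\mathbb H^\bullet(X,\calD_{poly}).
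\]
\end{thm}

\section{The curvature anomaly}\label{sec:anomaly}

\subsection{The obstruction}

\begin{prop}\label{prop:obstruction}
There is a universal constant $c\neq0$ with the following property. If $(X,\pi)$ has a quantization modulo $\hbar^3$, then there are $\kappa,\kappa'\in H^1(X,T_X)$ such that
\begin{align}
[\kappa,\pi]&=0,\qquad[\kappa,\Gamma_X]=0,\label{eq:first}\\
[\kappa,\kappa]&=[\pi,\,c\,\theta_X+\iota_{\kappa'}c_1].\label{eq:second}
\end{align}
\end{prop}

\begin{proof}
Consider operators $1+O(\hbar)$ with smooth coefficients and holomorphic derivatives only. They form a sheaf of nilpotent groups whose graded pieces are fine, so we can write $g_{ij}=h_i^{-1}h_j$ with such operators $h_i$. Transporting $\star_i$ and $\bar\partial$ by $h_i$ gives a global Maurer--Cartan element $\hbar a_1+\hbar^2a_2$, modulo $\hbar^3$, in the Dolbeault resolution of $\calD_{poly}$. Thus $a_1$ is closed and $[a_1,a_1]$ is exact.

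The element $a_1$ involves only operators with at least one argument. These form a direct summand of $\calD_{poly}$, because the Hochschild differential vanishes on $\calO$, and $\HKR$ respects this splitting. Hence the class of $a_1$ is $\HKR(\lambda\pi+\kappa_0)$, with no component in $H^2(X,\calO)$. Here $\kappa_0\in H^1(X,T_X)$, and $\lambda\ne0$ depends only on the normalization of $\HKR$. Since
\[
\td^{-1/2}=1-\tfrac14c_1+\tfrac1{32}c_1^2+\tfrac1{24}\ch_2+\dotsb,
\]
the preimage of this class under the isomorphism of Theorem \ref{thm:CV} has the form
\[
\lambda\pi+\kappa+b,\qquad b=\pm\tfrac{\lambda}{24}\theta_X+\iota_{\kappa''}c_1,\qquad\kappa,\kappa''\in H^1(X,T_X).
\]
Its bracket with itself vanishes. The components in $H^1(X,\Lambda^2T_X)$ and $H^2(X,T_X)$ give $[\kappa,\pi]=0$ and \eqref{eq:second}. Finally, $[\kappa,\Gamma_X]=0$ follows from $[\kappa,\pi]=0$, from \eqref{eq:Lch} and from the Leibniz rule.
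\end{proof}

\begin{rem}
In the notation of \cite{CMW}, the lowest order term of $F(R,R,\Pi)$ is the graph with two $R$ vertices joined in a wheel and one $\Pi$ vertex pointing to both. When $R$ represents the Atiyah class, this graph is a multiple of $\theta_X$. So \eqref{eq:second} says that the anomaly has to be compensated by a deformation of the complex structure, up to a Poisson cocycle. We will not use this interpretation in the proofs.
\end{rem}

\subsection{Cancellation in the K\"ahler case}
For comparison we recall the usual twisting argument, which goes back to \cite{NT,BK} in the symplectic case.

\begin{prop}\label{prop:kahler}
If $H^2(X,\C)\to H^2(X,\calO)$ is onto, for instance if $X$ is compact K\"ahler, then $(X,\pi)$ has a quantization.
\end{prop}

\begin{proof}
Choose a fine cover with Stein and contractible intersections. An algebroid quantization \cite{K2,CH} consists of data $\star_i,g_{ij}$ and a twisted cocycle $a_{ijk}\equiv1\bmod\hbar$ with $g_{ij}g_{jk}=\mathrm{Ad}(a_{ijk})g_{ik}$. Suppose that $a\equiv1\bmod\hbar^r$. The coefficient of $\hbar^r$ is a \v Cech cocycle of $\calO$, hence the sum of a constant cocycle $z$ and a coboundary. We multiply $a$ by the central cocycle $e^{-\hbar^rz}$, and remove the coboundary by composing the $g_{ij}$ with inner automorphisms. Then $a\equiv1\bmod\hbar^{r+1}$, and in the limit $a=1$.
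\end{proof}

\section{A family of K3 surfaces}\label{sec:K3}

\subsection{A rational curve in the period domain}
Let $H\cong\C^{22}$ be the complexified K3 lattice, with bilinear form $x\cdot y$. We use the following facts \cite[Chapters 6 and 7]{Huy}. Marked K3 surfaces have a fine, non-Hausdorff moduli space. Its period map to the quadric $\{x\cdot x=0\}\subset\PP(H)$ is a local isomorphism. A twistor family gives a section of the period map over a smooth conic.

A section of a local homeomorphism over a compact subset of a manifold extends to a neighborhood. Hence there is a family of marked K3 surfaces over a neighborhood $\mathcal U$ of the conic whose period map is the inclusion (compare \cite{BKS}).

Choose coordinates $(x_0,x_1,x_2,y_1,\dots,y_{19})$ on $H$ in which $x\cdot x=x_0x_2-x_1^2-\sum y_i^2$ and the conic lies in the plane $y=0$. Put $m:=40$, $z_i:=u^iv^{20-i}$ and
\begin{equation}\label{eq:x}
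x(u,v):=\Big(u^{40},\ u^{20}v^{20},\ v^{40}+\epsilon^2\sum_{i=1}^{19}z_i^2,\ \epsilon u^{20}z_1,\ \dots,\ \epsilon u^{20}z_{19}\Big).
\end{equation}
Then $x\cdot x=0$, and the components $x_0$ and $x_2$ have no common zero on $\PP^1$. For $\epsilon=0$ the map $x$ covers the conic. We fix $\epsilon\neq0$ so small that $x(\PP^1)\subset\mathcal U$. The $22$ components of $x$ are then linearly independent: they are a basis of the forms of degree $40$ divisible by $u^{20}$, together with $x_2$.

We denote by $g\colon Z\to\PP^1$ the resulting smooth family of K3 surfaces. We write $T_g$ and $\Omega^p_g$ for its relative tangent bundle and relative forms, and we omit pullbacks of bundles from $\PP^1$.

\subsection{Hodge bundles}
The Hodge filtration of the family is
\[
\calO(-m)\overset{x}{\hookrightarrow}\calF:=x^\perp\subset H\otimes\calO_{\PP^1},\qquad\calE:=\calF/\calO(-m).
\]
We have $\Omega^2_g=\calO(-m)$ and $T_g=\Omega^1_g(m)$. The nonzero direct images of $\calO_Z$ are $g_*\calO=\calO$ and $R^2g_*\calO=\calO(m)$. The only nonzero direct image of $\Omega^1_g$ is $R^1g_*\Omega^1_g=\calE$. There are exact sequences
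\begin{gather}
0\to\calO(-m)\to\calF\to\calE\to0,\label{eq:seq1}\\
0\to\calE\to(H\otimes\calO)/\calO(-m)\xrightarrow{\ \cdot\, x\ }\calO(m)\to0.\label{eq:seq2}
\end{gather}
Since the components of $x$ are linearly independent,
\begin{equation}\label{eq:nosections}
H^0(\PP^1,\calF(k))=0\qquad\text{for }k\le0 .
\end{equation}

We will often use that the Leray spectral sequence of a map to a curve degenerates for coherent direct images.

\begin{lem}\label{lem:d}
Let $\calG$ be a vector bundle on $\PP^1$. Up to sign, the maps induced by the relative differential,
\begin{align*}
H^0(\calE\otimes\calG)=H^1(Z,\Omega^1_g\otimes\calG)&\xrightarrow{\ \dd\ }H^1(Z,\Omega^2_g\otimes\calG)=H^1(\calG(-m)),\\
H^0(\calG(m))=H^2(Z,\calG)&\xrightarrow{\ \dd\ }H^2(Z,\Omega^1_g\otimes\calG)=H^1(\calE\otimes\calG),
\end{align*}
are the connecting maps of \eqref{eq:seq1} and \eqref{eq:seq2}, tensored with $\calG$.
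\end{lem}

\begin{proof}
The relative differential is linear over $\calO_{\PP^1}$. The two maps are the connecting maps for the filtration by degree of the complexes $\Omega^1_g\to\Omega^2_g$ and $\calO\to\Omega^1_g$, tensored with $\calG$. By Hodge theory on the fibers, the second direct images of these complexes are $\calF$ and $(H\otimes\calO)/\calO(-m)$, and the filtrations induce \eqref{eq:seq1} and \eqref{eq:seq2}. The claim follows from the Leray spectral sequence.
\end{proof}

\subsection{The anomaly of the family}
Let $\pi_0$ be the tautological nowhere vanishing section of $\Lambda^2T_g(-m)\cong\calO_Z$, and put
\[
\beta:=\iota_{\pi_0}\ch_2(T_g)\in H^2(Z,\calO(-m))=H^0(\PP^1,\calO)=\C .
\]
The second Chern number of a K3 surface is $24$, so $\beta\neq0$. The bracket of vertical polyvector fields is linear over the base. Hence $[\pi_0,\beta]$ is a well-defined class in $H^2(Z,T_g(-2m))$.

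\begin{prop}\label{prop:e}
The image $e$ of $[\pi_0,\beta]$ in $H^2(Z,T_Z(-2m))$ is nonzero.
\end{prop}

\begin{proof}
Under $T_g=\Omega^1_g(m)$ we have $[\pi_0,\beta]=\pm\dd\beta$. By Lemma \ref{lem:d}, this is a nonzero multiple of the extension class of \eqref{eq:seq2} in $H^1(\PP^1,\calE(-m))$.

Suppose that $e=0$. By the sequence $0\to T_g\to T_Z\to T_{\PP^1}\to0$, the extension class then comes from $H^1(\PP^1,T_{\PP^1}(-2m))$ through the Kodaira--Spencer map $T_{\PP^1}\to\calE(m)$. This map is the differential of the period map. So \eqref{eq:seq2} splits after dividing by the image of $T_{\PP^1}(-m)$. In other words, the surjection
\[
\operatorname{coker}\Big(\calO(1-m)^2\xrightarrow{(\partial_ux,\,\partial_vx)}H\otimes\calO\Big)\longrightarrow\calO(m)
\]
has a section. Dualizing, we get a nonzero map $V\to\calO(-m)$, where $V$ is the rank $20$ kernel of the map $\calO^{22}\to\calO(m-1)^2$ given by the gradients of the components of $x$.

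We show that no such map exists. The gradients of all components except $x_2$ are divisible by $u^{19}$. Hence so are all $2\times2$ minors, and
\[
\deg V\geq-(2\cdot39-19)=-59 .
\]
Let $V'\subset V$ be the subbundle of relations that do not involve $x_2$. After removing the common factor $u^{20}$, these are the relations among the first jets of all binary forms of degree $20$. They form the bundle $V'\cong\calO(-2)^{19}$, generated by the multiples of the square of the linear form vanishing at the given point. So $V/V'$ is a line bundle of degree at least $-59+38=-21$. Since $m=40$, we conclude that $\Hom(V,\calO(-m))=0$.
\end{proof}

\section{A compact Poisson manifold without quantization}\label{sec:poisson}

\subsection{Construction}
Put $n:=4m+1$ and let $C\subset\PP^2$ be the curve $u^n+v^n+w^n=0$. The projection $\phi\colon C\to\PP^1$, $(u:v:w)\mapsto(u:v)$, satisfies
\[
\phi_*\calO_C=\bigoplus_{j=0}^{n-1}w^j\calO(-j).
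\]

We add two auxiliary factors, which force every deformation of $C$ to remain a plane curve. Prescribing deformations by blowing up is a familiar device; see \cite{V}. Let $Y$ be the blow-up of $\PP^2$ at $(1:0:0)$, $(0:1:0)$, $(0:0:1)$ and $(1:1:1)$. None of these points lies on $C$. Let $B\subset\PP^2$ be their complement, and let $D\to B$ be the family whose fiber $D_b$ is the blow-up of $Y$ at $b$.

The surface $Y$ has $H^\bullet(Y,T_Y)=0$, and $H^\bullet(D_b,T_{D_b})=H^\bullet(Y,T_Y\otimes\mathfrak m_b)$. So $T_{D_b}$ has cohomology only in degree one, and the Kodaira--Spencer map $T_b\PP^2\to H^1(D_b,T_{D_b})$ is an isomorphism. Since $D_b$ is rational, $H^{>0}(D_b,\calO)=0$ and $H^2(D_b,\Lambda^2T_{D_b})=0$.

\begin{defn}[The manifold $X$]\label{defn:X}
We put
\[
W:=D|_C\times_CD|_C,\qquad X:=Z\times_{\PP^1}W,
\]
with projections $q\colon X\to Z$, $\rho\colon X\to W$ and $p\colon X\to C$. We write $\calV:=T_{X/W}=q^*T_g$ and define
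\[
\pi:=w^m\,q^*\pi_0\in H^0(X,\Lambda^2\calV).
\]
\end{defn}

The manifold $X$ is compact of dimension $7$. The bivector $\pi$ is Poisson, because it is tangent to the two-dimensional fibers of $\rho$. For a vector bundle $\calG$ on $Z$ we have
\begin{equation}\label{eq:expansion}
H^i(X,q^*\calG)=\bigoplus_{j=0}^{n-1}w^j\,H^i(Z,\calG(-j)).
\end{equation}

\begin{lem}\label{lem:classes}
We have $\theta_X=w^mq^*\beta$, and $\Gamma_X$ is a nonzero multiple of $\pi\theta_X$. Moreover, $\iota_{\kappa'}c_1=0$ for all $\kappa'\in H^1(X,T_X)$.
\end{lem}

\begin{proof}
The bundle $T_X$ is an extension of $\rho^*T_W$ by $\calV$, and $\pi$ annihilates forms pulled back from $W$. This gives $\theta_X$. Since $\pi$ lies in the line bundle $\Lambda^2\calV$, the map $\Lambda^2\pi^\sharp$ is a multiple of $\pi\otimes\pi$. This gives $\Gamma_X$.

We have $H^2(W,\calO)=0$ and $R^1\rho_*\calO=0$. So a class in $H^2(X,\calO)$ vanishes if it vanishes on every fiber $S$ of $\rho$. The canonical bundle of $X$ is pulled back from $W$, hence is trivial near $S$. Therefore $c_1$ and $\iota_{\kappa'}c_1$ vanish near $S$.
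\end{proof}

\subsection{First order deformations}
Put $\Theta:=T_{\PP^2}|_C$. Let $k\colon\Theta\to\calE(m)$ be the differential of the projection to $\PP^1$, followed by the Kodaira--Spencer map of $Z$. The K\"unneth formula gives $p_*T_{X/C}=R^2p_*T_{X/C}=0$ and
\[
\calT:=R^1p_*T_{X/C}=\calE(m)\oplus\Theta\oplus\Theta .
\]
The Kodaira--Spencer map of $p$ is $\ks(\xi)=(k\xi,\xi,\xi)$ for $\xi\in T_C$.

\begin{lem}\label{lem:deformations}
Every $\kappa\in H^1(X,T_X)$ can be written as $\kappa=\alpha+\mu$, with $\alpha\in H^1(X,\calV)$, in such a way that
\[
[\kappa,\kappa]=[\alpha,\alpha],\qquad[\kappa,\Gamma_X]=[\alpha,\Gamma_X].
\]
\end{lem}

\begin{proof}
Since $\ks$ is injective and $R^1p_*\calO=0$, we have $p_*T_X=0$ and $R^1p_*T_X=\calT/\ks(T_C)$. Let $N_C=\Theta/T_C$. The map
\[
(\alpha,\xi_1,\xi_2)\mapsto(\alpha-k\xi_1,\ \xi_1\bmod T_C,\ \xi_2-\xi_1)
\]
identifies this quotient with $\calE(m)\oplus N_C\oplus\Theta$. Hence
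\[
H^1(X,T_X)=H^0(C,\calE(m))\oplus H^0(C,N_C)\oplus H^0(C,\Theta).
\]
The first summand is $H^1(X,\calV)$. The second is the tangent space to the plane curves of degree $n$. The third is $\mathfrak{sl}_3$, because $T_{\PP^2}(-n)$ has no cohomology in degrees $0$ and $1$.

So any element $\mu$ of the last two summands is the Kodaira--Spencer class of a family
\[
X_t=Z\times_{\PP^1}\big(D|_{C_t}\times_{C_t}(h_t^*D)|_{C_t}\big),
\]
where $C_t$ is a family of plane curves and $h_t\in\mathrm{PGL}_3$, with $C_0=C$ and $h_0=1$. In particular $[\mu,\mu]=0$. A class $w^jq^*\nu$ with $\nu\in H^i(Z,\Lambda^rT_g(-j))$ is defined on the whole family, so its bracket with $\mu$ vanishes. By \eqref{eq:expansion} and Lemma \ref{lem:classes}, both $\alpha$ and $\Gamma_X$ are sums of such classes.
\end{proof}

The next lemma is the reason for taking two copies of $D$.

\begin{lem}\label{lem:injective}
The map $H^1(C,\calO(2m))=H^3(X,\Lambda^2\calV)\to H^3(X,\Lambda^2T_X)$ is injective.
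\end{lem}

\begin{proof}
The equality holds because $\Lambda^2\calV=p^*\calO(m)$ has $R^2p_*\Lambda^2\calV=\calO(2m)$ and $R^3p_*\Lambda^2\calV=0$. By the Leray spectral sequence it is enough to find a retraction of $R^2p_*\Lambda^2\calV\to R^2p_*\Lambda^2T_X$.

The wedge and cup products give a symmetric product $\calT\times\calT\to R^2p_*\Lambda^2T_{X/C}$, written $t\cdot t'$. Consider
\[
0\to\Lambda^2T_{X/C}\to\Lambda^2T_X\to T_{X/C}\otimes p^*T_C\to0 .
\]
Since $R^2p_*T_{X/C}=0$, the sheaf $R^2p_*\Lambda^2T_X$ is the quotient of $R^2p_*\Lambda^2T_{X/C}$ by $\ks(T_C)\cdot\calT$.

By the K\"unneth formula, $R^2p_*\Lambda^2T_{X/C}$ contains as independent direct summands $R^2p_*\Lambda^2\calV$ and the three tensor products of two distinct summands of $\calT$. The product of two sections of the same copy of $\Theta$ is zero, because $H^2(D_b,\Lambda^2T_{D_b})=0$. Now take a symmetric form $\mathsf b$ on $\calT$ with values in $R^2p_*\Lambda^2\calV$ that equals the product on $\calE(m)$ and vanishes on each copy of $\Theta$. By the above, $\mathsf b(t,t')=r(t\cdot t')$ for some retraction $r$ of $R^2p_*\Lambda^2T_{X/C}$ onto $R^2p_*\Lambda^2\calV$. We choose
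\[
\mathsf b(t,t'):=\tfrac12\big(r_1t\cdot r_2t'+r_2t\cdot r_1t'\big),\qquad r_i(\alpha,\xi_1,\xi_2):=\alpha-k\xi_i .
\]
Both $r_i$ vanish on $\ks(T_C)$. Hence $r$ descends to the quotient.
\end{proof}

\subsection{Detecting the anomaly}
Using \eqref{eq:expansion}, we define
\[
\ell\colon H^2(X,T_X)\xrightarrow{\ \dd q\ }H^2(X,q^*T_Z)\xrightarrow{\ \text{coefficient of }w^{2m}\ }H^2(Z,T_Z(-2m)).
\]

\begin{prop}\label{prop:key}
We have $\ell([\pi,\theta_X])\neq0$. On the other hand, $\ell([\kappa,\kappa])=0$ for every $\kappa\in H^1(X,T_X)$ with $[\kappa,\Gamma_X]=0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:classes}, $[\pi,\theta_X]=w^{2m}q^*[\pi_0,\beta]$. So $\ell([\pi,\theta_X])=e$, which is nonzero by Proposition \ref{prop:e}.

For the second claim, Lemma \ref{lem:deformations} allows us to assume that $\kappa=\alpha\in H^1(X,\calV)$. Define the divergence of a local section $\xi$ of $\calV$ by $L_\xi\pi_0=-\Div(\xi)\pi_0$. Under $T_g=\Omega^1_g(m)$ it is the relative differential, up to sign. Put
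\[
a:=\Div\alpha\in H^1(X,\calO)=H^1(C,\calO).
\]
We claim that $a=0$.

First, $L_\xi(\pi\otimes\pi)=-2\Div(\xi)\,\pi\otimes\pi$. Together with \eqref{eq:Lch}, this gives $[\alpha,\Gamma_X]=\pm2a\,\Gamma_X$ in $H^3(X,\Lambda^2\calV)$. By Lemma \ref{lem:classes} this is a nonzero multiple of $w^{2m}a\in H^1(C,\calO(2m))$. The hypothesis and Lemma \ref{lem:injective} give $w^{2m}a=0$.

Second, by Lemma \ref{lem:d}, $\pm a$ is the image of $\alpha$ under the connecting map of
\begin{equation}\label{eq:seqC}
0\to\calO_C\xrightarrow{\ x\ }\phi^*\calF(m)\to\phi^*\calE(m)\to0 .
\end{equation}
So $a$ maps to zero in $H^1(C,\phi^*\calF(m))$, and hence in $H\otimes H^1(C,\calO(m))$. In particular $x_0a=x_2a=0$.

By Serre duality, $a$ is a linear functional on the forms of degree $n-3=4m-2$ in $u,v,w$. We have shown that it vanishes on the ideal $(x_0,x_2,w^{2m})$. This ideal is a complete intersection of degrees $m,m,2m$, so it contains all forms of degree greater than $4m-3$. This proves the claim.

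By \eqref{eq:seqC}, $\alpha$ now lifts to
\[
H^0(C,\phi^*\calF(m))=\bigoplus_jw^jH^0(\PP^1,\calF(m-j)).
\]
The summands with $j\geq m$ vanish by \eqref{eq:nosections}. Hence $\alpha=\sum_{j<m}w^jq^*\alpha_j$ with $\alpha_j\in H^1(Z,T_g(-j))$, and
\[
[\alpha,\alpha]=\sum_{i,j<m}w^{i+j}q^*[\alpha_i,\alpha_j].
\]
The coefficient of $w^{2m}$ is zero.
\end{proof}

\begin{thm}\label{thm:poisson}
The compact complex Poisson manifold $(X,\pi)$ of Definition \ref{defn:X} has no quantization modulo $\hbar^3$.
\end{thm}

\begin{proof}
Otherwise Proposition \ref{prop:obstruction} and Lemma \ref{lem:classes} give $\kappa$ with $[\kappa,\Gamma_X]=0$ and $[\kappa,\kappa]=c[\pi,\theta_X]$. Applying $\ell$ contradicts Proposition \ref{prop:key}.
\end{proof}

\section{The symplectic groupoid}\label{sec:groupoid}

\subsection{The local groupoid}
Every complex Poisson manifold has a holomorphic local symplectic groupoid. See \cite{CDW} for the smooth case and \cite{BX} for the holomorphic one. We only need the following part of its structure:
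\begin{itemize}
\item a holomorphic symplectic manifold $(M,\omega)$, with Poisson bivector $\Pi$, containing $X$ as a Lagrangian submanifold;
\item a holomorphic antisymplectic involution $I$ of $M$ (the inversion) with fixed locus $X$;
\item a holomorphic Poisson submersion $\sigma\colon M\to X$ (the source) with $\sigma|_X=\mathrm{id}$, whose fibers are symplectically orthogonal to those of the anti-Poisson map $\tau:=\sigma\circ I$.
\end{itemize}

\begin{thm}\label{thm:symplectic}
Let $(X,\pi)$ be as in Definition \ref{defn:X}. No open neighborhood of $X$ in $M$ has a quantization modulo $\hbar^3$.
\end{thm}

\subsection{Restriction to the units}
We have $T_M|_X=T_X\oplus N$, where the summands are the eigenbundles of $I$. By the \textsf{tangential part} of a polyvector field on $M$ we mean the component of its restriction in $\Lambda^\bullet T_X$.

On $I$-invariant polyvector fields, taking the tangential part preserves the Schouten bracket. To see this, use coordinates $(x,y)$ with $I(x,y)=(x,-y)$. Invariant fields have even degree in $(y,\partial_y)$, and the terms of positive degree form an ideal for the bracket.

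Let $f$ be a local function on $X$. The involution exchanges $\Pi^\sharp\dd\sigma^*f$ and $-\Pi^\sharp\dd\tau^*f$. The map $\dd\sigma$ sends the first field to $\pi^\sharp\dd f$ and the second to zero. Therefore
\begin{equation}\label{eq:half}
\Pi^\sharp\dd\sigma^*f\ \text{ and }\ -\Pi^\sharp\dd\tau^*f\quad\text{both have tangential part }\ \tfrac12\pi^\sharp\dd f .
\end{equation}

\begin{lem}\label{lem:M}
We have $\theta_M=\sigma^*\theta_X-\tau^*\theta_X$. The class $\Gamma_M$ is $I$-invariant, and its tangential part is $\frac12\Gamma_X$.
\end{lem}

\begin{proof}
The map $\Pi^\sharp$ identifies $\tau^*\Omega^1_X$ with $\ker\dd\sigma$. So $T_M$ is an extension of $\sigma^*T_X$ by $\tau^*\Omega^1_X$, and $\ch_2(M)=\sigma^*\ch_2(X)+\tau^*\ch_2(X)$. The first claim follows because $\sigma$ is Poisson and $\tau$ is anti-Poisson. The class $\Gamma_M$ is invariant since it is quadratic in $\Pi$. By \eqref{eq:half}, each of the two summands contributes $\frac14\Gamma_X$ to its tangential part.
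\end{proof}

\begin{lem}\label{lem:vanishing}
\begin{enumerate}
\item Every $\nu_0\in H^1(X,\Omega^1_X)$ with $\dd\nu_0=0$ in $H^1(X,\Omega^2_X)$ is pulled back from $H^1(W,\Omega^1_W)$.
\item $H^1(X,\rho^*T_W\otimes q^*T_Z)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The image of $\nu_0$ in $H^1(X,q^*\Omega^1_g)$ is closed for the relative differential. By Lemma \ref{lem:d} it lifts to $H^0(C,\phi^*\calF)$, which is zero by \eqref{eq:nosections}. So $\nu_0$ comes from $H^1(X,\rho^*\Omega^1_W)$. This group equals $H^1(W,\Omega^1_W)$ because $R^1\rho_*\calO=0$.

(2) The period map is not constant, so $g_*T_Z=0$. By flat base change and the Leray spectral sequence of $\rho$, the group is $H^0(W,T_W\otimes\calG)$, where $\calG$ is the pullback of the coherent sheaf $\phi^*R^1g_*T_Z$ on $C$. On each fiber of $W\to C$ the bundle $T_W$ has no sections, because the fiber has no vector fields and its Kodaira--Spencer class is nonzero. A coherent sheaf on $C$ is an iterated extension of vector bundles and skyscraper sheaves. Hence the group vanishes.
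\end{proof}

\subsection{Proof of Theorem \ref{thm:symplectic}}
Suppose that a neighborhood of $X$ has a quantization modulo $\hbar^3$. After shrinking we may assume that it is $I$-invariant, and we call it $M$. The canonical bundle of $M$ is trivial. So Proposition \ref{prop:obstruction} gives $\kappa\in H^1(M,T_M)$ with
\begin{equation}\label{eq:onM}
[\kappa,\Pi]=0,\qquad[\kappa,\Gamma_M]=0,\qquad[\kappa,\kappa]=c[\Pi,\theta_M].
\end{equation}
We restrict all sheaves on $M$ to their germs along $X$. Then $I$ acts on the sheaves themselves and splits them into invariant and anti-invariant parts.

\subsubsection{The tangential part}
Let $\kappa_X\in H^1(X,T_X)$ be the tangential part of $\kappa$. It is also the tangential part of the invariant part $\kappa^+$ of $\kappa$. Since $\Gamma_M$ is invariant, \eqref{eq:onM} gives $[\kappa^+,\Gamma_M]=0$. Taking tangential parts and using Lemma \ref{lem:M}, we get $[\kappa_X,\Gamma_X]=0$. By Proposition \ref{prop:key},
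\begin{equation}\label{eq:tangential}
\ell([\kappa_X,\kappa_X])=0 .
\end{equation}

\subsubsection{The normal part}
Contraction with $\omega$ followed by pullback to $X$ is a surjective map of sheaves $T_M\to\Omega^1_X$. Since $X$ is Lagrangian, its kernel consists of the vector fields tangent to $X$. Let $\nu_0\in H^1(X,\Omega^1_X)$ be the image of $\kappa$. It is closed, because $[\kappa,\Pi]=0$ means $L_\kappa\omega=0$. By Lemma \ref{lem:vanishing}(1), $\nu_0=\rho^*\nu$ with $\nu\in H^1(W,\Omega^1_W)$.

For a local $1$-form $\lambda$ on $W$, let $\tilde\lambda$ be the vector field on $M$ with $\iota_{\tilde\lambda}\omega=\sigma^*\rho^*\lambda$. Functions pulled back from $W$ are Casimir functions of $\pi$. Hence $\tilde\lambda$ is tangent to the fibers of $\sigma$, and its tangential part is zero by \eqref{eq:half}. Applying this map to $\nu$, we obtain a class $\tilde\nu$ and a decomposition
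\[
\kappa=\tilde\nu+\kappa_1 .
\]
Here $\kappa_1$ is represented by vector fields tangent to $X$, and its restriction to $X$ is $\kappa_X$.

\subsubsection{The contradiction}
For a class in $H^2(M,T_M)$, let $\ell_M$ be obtained by restricting to $X$, applying $\dd\sigma$ and then applying $\ell$. We evaluate it on the three terms of $[\kappa,\kappa]$.
\begin{itemize}
\item $\ell_M([\kappa_1,\kappa_1])=\ell([\kappa_X,\kappa_X])=0$ by \eqref{eq:tangential}.
\item $\ell_M([\tilde\nu,\tilde\nu])=0$, because vector fields tangent to the fibers of $\sigma$ are closed under the bracket.
\item $\ell_M([\tilde\nu,\kappa_1])=0$, as we now show.
\end{itemize}
Let $\xi$ be a local vector field on $M$ and $f$ a local function on $Z$. Since $\tilde\lambda$ annihilates $\sigma^*q^*f$, we have
\[
[\tilde\lambda,\xi](\sigma^*q^*f)=\tilde\lambda\big(\xi(\sigma^*q^*f)\big).
\]
The right hand side is $\calO$-linear in $\lambda$ and a derivation in $f$. Its restriction to $X$ therefore defines a $\C$-linear map of sheaves
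\[
\nabla\colon T_M\to\rho^*T_W\otimes q^*T_Z,\qquad \dd q\,\dd\sigma\,[\tilde\lambda,\xi]\big|_X=\langle\lambda,\nabla\xi\rangle .
\]
Thus the image of $[\tilde\nu,\kappa_1]$ in $H^2(X,q^*T_Z)$ is $\pm\langle\nu,\nabla\kappa_1\rangle$. It vanishes because $\nabla\kappa_1=0$ by Lemma \ref{lem:vanishing}(2).

We conclude that $\ell_M([\kappa,\kappa])=0$. On the other hand, $\dd\sigma$ maps $[\Pi,\sigma^*\theta_X]|_X$ to $[\pi,\theta_X]$ and $[\Pi,\tau^*\theta_X]|_X$ to zero. By Lemma \ref{lem:M} and Proposition \ref{prop:key},
\[
\ell_M([\Pi,\theta_M])=\ell([\pi,\theta_X])\neq0 .
\]
This contradicts the last equation in \eqref{eq:onM}. \qed

\begin{rem}
The endomorphisms of a global object of an algebroid quantization form a quantization. So Theorems \ref{thm:poisson} and \ref{thm:symplectic} say that no algebroid quantization of $X$ or of $M$, canonical or not, has a global object.
\end{rem}

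\section{Outlook}\label{sec:outlook}

\subsection{Algebraic targets}
Our argument depends on \eqref{eq:nosections}. This fails for a polarized family of K3 surfaces, where the polarization is a section of $\calF$. It remains open whether every smooth quasi-projective Poisson variety has a quantization by a sheaf of algebras.

\subsection{Compact symplectic targets}
The manifold $M$ is not compact. By Proposition \ref{prop:kahler}, a compact holomorphic symplectic manifold without quantization would have to be non-K\"ahler. We do not know whether one exists.

\subsection{The Poisson Sigma Model with corners}
The construction of \cite{CMW} uses one global counterterm on the boundary components where $\boldsymbol\eta=0$. For complex targets our results indicate that such counterterms should be chosen chart by chart, with their failure to glue recorded by an algebroid stack. It would be interesting to develop the BV-BFV formalism with alternating boundary conditions in this form.

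\end{document}
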